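\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\mult}{{\rm mult}}

\begin{document}

\title[A Milnor number for arbitrary isolated singularities]
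{The derived de Rham complex and a Milnor number for arbitrary
isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a Milnor number for every isolated singularity of a complex
analytic variety by means of a truncation of the derived de Rham
complex. For complete intersections it is the usual one. We show that
it keeps the main properties of the classical invariant in every
dimension and codimension. It vanishes only at smooth points. It is
upper semicontinuous, and its jump in a flat deformation bounds all
the vanishing Betti numbers. Its constancy implies Thom's condition
and, together with that of the numbers of the linear sections, the
Whitney conditions. Finally, only finitely many topological types of a
given dimension have a given Milnor number.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
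%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The Milnor number of an isolated hypersurface singularity owes much of
its usefulness to four properties.
\begin{enumerate}
\item It is non-negative and vanishes only at smooth points.
\item It is upper semicontinuous, and its jump in a deformation
accounts for the homology of the nearby fibre.
\item If it is constant in a family, then the singular point does not
split and Thom's condition holds \cite{LS, T1}. If the Milnor numbers
of the generic linear sections are constant too, then the Whitney
conditions hold \cite{T1}.
\item In each dimension it takes a given value on only finitely many
topological types.
\end{enumerate}
There are similar theories for complete intersections \cite{Gr, Ga}
and, as regards deformations, for curves \cite{BG}. What the Milnor
number of a general isolated singularity ought to be is Question 7.4
in the survey \cite{Se} of J. Seade. One cannot simply take the
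homology of a smoothing. A singularity may have no smoothing, it may
have smoothings with different Betti numbers \cite{P}, and a Milnor
fibre may be a rational homology ball.

W. Ebeling, S. M. Gusein-Zade and J. Seade \cite{EGS} proposed the
difference $\nu(V,0)$ between the homological and the radial index of
a 1-form (see also \cite{Z}). For curves and for Pinkham's example
they identified it, up to sign, with the reduced Euler characteristic
of the complex $\cO_{V,0}\to\dots\to\Omega^n_{V,0}$ of K\"ahler forms,
$n=\dim V$. The properties (1)--(4) are not addressed there. The
difficulty with (2) and (3) is that the modules of relative K\"ahler
forms of a flat family need not be flat.

Here we replace each module $\Omega^p_{V,0}$, $p\le n$, by the $p$-th
exterior power of the cotangent complex, and we add up the dimensions
of the reduced cohomology groups in degrees $0,\dots,n$. The resulting
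number $\mu(V,0)$ is the usual Milnor number for complete
intersections. We prove that it has all four properties for arbitrary
isolated singularities: see Proposition \ref{p:smooth} and Theorems
\ref{t:semi}, \ref{t:thom}, \ref{t:whitney} and \ref{t:finite}. In (2)
the classical equality becomes an inequality, as it must by \cite{P}.
No assumption is made on smoothability, on depth or on the form of the
equations. The numerical criteria for the Whitney conditions beyond
complete intersections in \cite{GR, Ra} concern determinantal
singularities or use invariants computed from the family. Ours is only
a sufficient condition, but it involves nothing except the individual
fibres.

Several tools are borrowed. The complex itself is familiar from cyclic
homology \cite{FT}. To study a Milnor number through the coherence of
relative de Rham cohomology is the method of \cite{Gr, BG}; we use the
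coherence theorem of D. van Straten \cite{vS}. Lemma \ref{l:split} is
a variant of the splitting theorem of T. Bloom and M. Herrera
\cite{BH}. To read the Whitney conditions from the exceptional divisor
of a blown-up conormal space is the method of B. Teissier \cite{T2}.

\bigskip
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The truncated derived de Rham complex}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By an {\em isolated singularity} we mean a reduced germ
$(V,0)\subset(\bC^N,0)$ of pure dimension $n\ge1$ which is smooth
outside the origin. It may be smooth at the origin too. We write
$b_k$ and $\widetilde b_k$ for the Betti numbers and the reduced Betti
numbers. In order to treat linear sections of germs of small depth, we
work with slightly more general objects.

Let $B\subset\bC^N$ be an open ball. A {\em model} on $B$ is a sheaf
$R=\cO_B[y_1,y_2,\dots]$ of free graded commutative $\cO_B$-algebras
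with an $\cO_B$-linear derivation $\delta$ of degree $1$,
$\delta^2=0$. The generators $y_j$ have negative degrees, and there
are finitely many in each degree. A model defines a complex subspace
$V\subset B$ with $\cO_V=\cH^0(R)$. It is a {\em resolvent} of $V$ if
$\cH^q(R)=0$ for $q<0$. We say that $R$ has {\em dimension $n$ and
isolated singularities} if, outside a finite set $\Sigma\subset V$, it
is a resolvent and $V$ is a manifold of dimension $n$.

Let $\Omega^p_R$ be the free $R$-module of forms of degree $p$ in the
$dx_i$ and the $dy_j$, and let $\Omega^{p,q}_R$, $q\le0$, be its part
of internal degree $q$. This is a free $\cO_B$-module of finite rank.
One has the anticommuting differentials
$d:\Omega^{p,q}_R\to\Omega^{p+1,q}_R$ and
$\delta:\Omega^{p,q}_R\to\Omega^{p,q+1}_R$. For a resolvent,
$(\Omega^p_R,\delta)$ represents the $p$-th exterior power of the
cotangent complex of $V$. We use the following standard facts, and
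their analogues for relative forms over a disc (see \cite{Pa, BF}).

\smallskip
(a) A complex subspace of a neighbourhood of $\overline B$ has a
resolvent on $B$. Any two resolvents of a germ, possibly in different
embeddings, are connected by a morphism which induces the identity on
its local ring.

\smallskip
(b) A morphism of models which is a quasi-isomorphism induces
quasi-isomorphisms of the complexes $(\Omega^p_R,\delta)$.

\smallskip
(c) One has $\cH^0(\Omega^p_R,\delta)=\Omega^p_V$. At a smooth point
of $V$ at which $R$ is a resolvent, $(\Omega^p_R,\delta)$ is a
resolution of $\Omega^p_V$. Outside $V$ it is acyclic.

\begin{definition}
Let $R$ be a model of dimension $n$ with isolated singularities. Its
{\em truncated derived de Rham complex} $K=K(R)$ is the quotient of
the total complex of $\Omega^{\bullet,\bullet}_R$ by the forms with
$p>n$:
$$K^k=\bigoplus_{p+q=k,\ 0\le p\le n}\Omega^{p,q}_R\,,
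\qquad\mbox{with the differential } d+\delta\,.$$
\end{definition}

The complex $K$ lies in degrees $\le n$. It is acyclic outside $V$, so
we may restrict it to $V$. By (c) it maps onto the complex
$$\Omega^{\le n}_V:\quad \cO_V\to\Omega^1_V\to\dots\to\Omega^n_V\,,$$
and on $V\setminus\Sigma$ it is quasi-isomorphic to the constant sheaf
$\bC$. For $x\in V$, evaluation of functions at $x$ splits the
inclusion of the constants into the stalk $K_x$. We denote the
cohomology of $K_x/\bC$ by $\widetilde H^k(K_x)$.

\begin{lemma}\label{l:split}
For all $k$,
$$H^k(V,K)\cong H^k(V;\bC)\oplus
\bigoplus_{x\in\Sigma}\widetilde H^k(K_x)\,.$$
\end{lemma}

\begin{proof}
Let $Q$ be the cone of $\bC_V\to K$. Its cohomology sheaves are
supported on $\Sigma$ and have the stalks $\widetilde H^k(K_x)$. It is
enough to show that the connecting morphism $Q\to\bC_V[1]$ is zero.

Let $j$ be the inclusion of $U=V\setminus\Sigma$, and let $K'$ be the
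kernel of the evaluation $K\to\bigoplus_{x\in\Sigma}\bC_x$. Then $Q$
is also the cone of $j_!\bC_U\to K'$, and the connecting morphism
factors through $Q\to j_!\bC_U[1]$. So it suffices to find a left
inverse of $j_!\bC_U\to K'$ in the derived category.

Choose a manifold $Y$ of dimension $n$ and a proper map $\pi:Y\to V$
which is an isomorphism over $U$ and for which $E=\pi^{-1}(\Sigma)$ is
a normal crossing divisor. The forms on $Y$ whose pull-backs to all
components of $E$ vanish make up the complex
$\cA=\Omega^\bullet_Y(\log E)(-E)$. It resolves the extension by zero
of $\bC_{Y\setminus E}$, so $R\pi_*\cA\cong j_!\bC_U$. The components
of $E$ are contracted to points, and $\cA^p=0$ for $p>n$. Therefore
the map $K\to\Omega^{\le n}_V$ followed by pull-back gives a morphism
$K'\to R\pi_*\cA$. The composition $j_!\bC_U\to K'\to j_!\bC_U$ is the
identity on $U$, and hence is the identity.
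\end{proof}

Now let $D$ be a disc around $0$ with coordinate $t$. A {\em family of
models} of dimension $n$ consists of a model $\cR$ on $B\times D$,
defining a subspace $\cV$ which contains the origin, and an analytic
set $\Sigma\subset\cV$, subject to two conditions. First, $\Sigma$ is
finite over $D$ and meets $B\times\{0\}$ at most at the origin.
Second, outside $\Sigma$ the model $\cR$ is a resolvent, $\cV$ is a
manifold of dimension $n+1$, and $t$ is a submersion on $\cV$.

The fibres $R_c=\cR/(t-c)\cR$ are then models of dimension $n$ with
isolated singularities; they define the fibres $V_c$ of $\cV$. We
always take for $B$ a Milnor ball of $(V_0,0)$, and $D$ so small that
everything is defined near $\overline B\times\overline D$ and that all
$V_c$ are smooth along $\partial B$ and transversal to it. A resolvent
of the total space of a flat deformation of an isolated singularity is
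a family of models, and by flatness $R_c$ is then a resolvent of
$V_c$.

Let $\cK$ be the complex formed in the same way from the relative
forms $\Omega^{p,q}_{\cR/D}$, $p\le n$. Its terms are free
$\cO_{B\times D}$-modules, its differential is $\cO_D$-linear, and
$\cK/(t-c)\cK=K(R_c)$.

\begin{proposition}\label{p:coh}
The $\cO_D$-modules $R^kt_*\cK$, $k\ge0$, are coherent.
\end{proposition}

\begin{proof}
We use the following case of \cite{vS}, Theorem 1. Consider a bounded
complex of coherent sheaves near $\overline B\times\overline D$ whose
differentials are $\cO_D$-linear differential operators. Suppose that
near $\partial B\times\overline D$ there is a smooth vector field,
tangent to the fibres of $t$ and transversal to the spheres
$\partial B\times\{c\}$, along whose trajectories the cohomology
sheaves are constant. Then the direct images of the complex under
$t:B\times D\to D$ are coherent.

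Let $\overline\cK$ be the quotient of $\cK$ in which
$\Omega^{p,q}_{\cR/D}$ is replaced by $0$ for $q<-n$, and
$\Omega^{p,-n}_{\cR/D}$ by its quotient by the image of $\delta$. It
is a bounded complex of coherent sheaves. For each $p$, the
$\delta$-cohomology of the kernel of $\cK\to\overline\cK$ lies in
internal degrees $<-n$, and by (c) it is supported on $\Sigma$. So the
cohomology sheaves of this kernel lie in negative total degrees and
are supported on $\Sigma$. Since $\Sigma$ is finite over $D$, we get
$R^kt_*\cK\cong R^kt_*\overline\cK$ for $k\ge0$.

By the relative Poincar\'e lemma, outside $\Sigma$ the only non-zero
cohomology sheaf of $\overline\cK$ is $(t^{-1}\cO_D)|_{\cV}$, extended
by zero. Any vector field as above which is tangent to $\cV$ satisfies
the hypothesis. Such a field exists because the fibres $V_c$ are
smooth along $\partial B$ and transversal to it.
\end{proof}

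Applying this to a constant family and using Lemma \ref{l:split}, we
see that the spaces $\widetilde H^k(K_x)$, $k\ge0$, are finite
dimensional.

\bigskip
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Milnor number and its semicontinuity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{definition}
For a model $R$ of dimension $n$ with isolated singularities and a
point $x\in V$, put
$$\mu_k(R,x)=\dim_\bC\widetilde H^k(K(R)_x)\,,\qquad
\mu(R,x)=\sum_{k=0}^n\mu_k(R,x)\,.$$
If $R$ is a resolvent of an isolated singularity $(V,0)$, we write
$\mu_k(V,0)$ and $\mu(V,0)$, and we call $\mu(V,0)$ the {\em Milnor
number} of $(V,0)$.
\end{definition}

By (a) and (b) the numbers $\mu_k(V,0)$ depend only on the analytic
type of $(V,0)$. For any model the top one is given by K\"ahler forms:
\begin{equation}\label{e:top}
\mu_n(R,x)=\dim_\bC\Omega^n_{V,x}/d\Omega^{n-1}_{V,x}\,.
\end{equation}

\begin{proposition}\label{p:icis}
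For an isolated complete intersection singularity, $\mu_k(V,0)=0$ for
$k<n$, and $\mu(V,0)$ is the usual Milnor number.
\end{proposition}

\begin{proof}
Take for $R$ the Koszul complex of the equations. The complex
$\Omega^p_R$ is quasi-isomorphic to $\Omega^p_R\otimes_R\cO_V$. This
is a complex of free $\cO_V$-modules of length at most $p$ whose
cohomology in negative degrees is supported at the origin. For
$p\le n={\rm depth}\,\cO_{V,0}$ it is a resolution of $\Omega^p_V$, by
the acyclicity lemma \cite{PS}. So $K$ is quasi-isomorphic to
$\Omega^{\le n}_V$. By \cite{Gr}, \S5, the latter satisfies the
Poincar\'e lemma in degrees $<n$, and the dimension of
$\Omega^n_{V,0}/d\Omega^{n-1}_{V,0}$ is the Milnor number.
\end{proof}

\begin{proposition}\label{p:smooth}
If $(V,x)$ has embedding dimension $N$, then
$\mu_n(R,x)\ge\binom{N}{n+1}$. In particular, an isolated singularity
has Milnor number $0$ if and only if it is smooth.
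\end{proposition}

\begin{proof}
In a minimal embedding the ideal $I$ of $V$ lies in the square of the
maximal ideal $\mathfrak m$. The map $\eta\mapsto(d\eta)(x)$ from
$n$-forms on $\bC^N$ to $\bigwedge^{n+1}\mathfrak m/\mathfrak m^2$ is
surjective. It kills $I\Omega^n$, $dI\wedge\Omega^{n-1}$ and the exact
forms. Now use (\ref{e:top}).
\end{proof}

\begin{theorem}\label{t:semi}
Let $V_t$ be a flat deformation of an isolated singularity $(V,0)$ of
dimension $n$. There are integers $\tau_0,\dots,\tau_n\ge0$ and
$\tau_{n+1}=0$ such that, for small $t\ne0$ and $0\le k\le n$,
\begin{equation}\label{e:law}
\mu_k(V,0)=\widetilde b_k(V_t)+\sum_{x\in V_t}\mu_k(V_t,x)
+\tau_k+\tau_{k+1}\,.
\end{equation}
In particular,
\begin{equation}\label{e:semi}
\mu(V,0)\ \ge\ \sum_k\widetilde b_k(V_t)+\sum_{x\in V_t}\mu(V_t,x)\,.
\end{equation}
The same holds for the numbers $\mu_k(R_t,x)$ in any family of models.
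\end{theorem}

\begin{proof}
By Proposition \ref{p:coh} the stalk at $0$ of $\cH^k=R^kt_*\cK$,
$k\ge0$, is the sum of a free module of some rank $r_k$ and of some
number $\tau_k$ of non-zero cyclic torsion modules. After shrinking
$D$, the sheaves $\cH^k$ are locally free outside $0$. The exact
sequence
$$0\to\cK\stackrel{t-c}{\longrightarrow}\cK\to K(R_c)\to0$$
gives exact sequences
$$0\to\cH^k_c/(t-c)\cH^k_c\to H^k(V_c,K(R_c))\to
{\rm Ker}\,(t-c:\cH^{k+1}_c\to\cH^{k+1}_c)\to0\,.$$
So the middle term has dimension $r_k$ for $c\ne0$, and
$r_k+\tau_k+\tau_{k+1}$ for $c=0$. By Lemma \ref{l:split} this
dimension is $b_k(V_c)+\sum_x\mu_k(R_c,x)$. Since $V_0$ is
contractible, (\ref{e:law}) follows. For $k>n$ the dimension at $c=0$
is zero. Hence $\tau_k=0$ and $b_k(V_c)=r_k=0$ for $k>n$.
\end{proof}

\begin{corollary}\label{c:bounds}
The Milnor fibre $F$ of any smoothing of $(V,0)$ satisfies
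$\widetilde b_k(F)\le\mu_k(V,0)$ for all $k$, and
$$b_n(F)-\widetilde b_{n-1}(F)\ \ge\ \mu_n(V,0)-\mu_{n-1}(V,0)\,.$$
If $\mu_k(V,0)=0$ for $0\le k<n$, then the same is true at all points
of any nearby fibre $V_t$, the reduced rational homology of $V_t$ lies
in degree $n$, and one has the law of conservation of number
$$\mu(V,0)=b_n(V_t)+\sum_{x\in V_t}\mu(V_t,x)\,.$$
\end{corollary}

\begin{proof}
The first inequality is part of (\ref{e:law}). For the second,
subtract the equations (\ref{e:law}) with $k=n$ and $k=n-1$. Under the
last hypothesis, all terms of (\ref{e:law}) vanish for $k<n$, and
$\tau_n$ is one of them.
\end{proof}

\begin{example}
For a curve singularity, $\mu_1(C,0)=\dim\Omega^1_{C,0}/d\cO_{C,0}$ is
the invariant $\nu(C,0)$, by \cite{EGS}. The number $\mu_0(C,0)$ is
the length of the kernel of $I/I^2\to\Omega^1_{\bC^N}\otimes\cO_C$.
For the three coordinate axes in $\bC^3$ this kernel is spanned by
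$xyz$. One has $\mu_0=1$ and $\mu_1=3$, and the Milnor fibre has
$b_1=2$. So the second inequality of Corollary \ref{c:bounds} is an
equality here.
\end{example}

\begin{example}
Let $(S,0)\subset(\bC^5,0)$ be the cone over the rational normal
quartic. The K\"ahler forms on a cone satisfy the Poincar\'e lemma, so
the computation in \cite{EGS} gives $\mu_2(S,0)=10=\binom53$. Thus the
bound of Proposition \ref{p:smooth} is attained. The two smoothings
found in \cite{P} have $b_2=1$ and $b_2=0$. Hence no invariant of the
singularity can turn (\ref{e:semi}) into an equality for all
deformations.
\end{example}

\begin{example}
Theorem \ref{t:semi} fails if $K$ is replaced by $\Omega^{\le n}_V$.
Let $V$ be the cone over a smooth hyperplane section $Z$ of
$\bP^1\times\bP^1\times\bP^1\subset\bP^7$. It has a smoothing with
Milnor fibre $(\bP^1)^3\setminus Z$, for which $b_2=2$. Hence
$\mu_2(V,0)\ge2$, whereas $\Omega^{\le3}_{V,0}$ is exact in degree $2$.
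\end{example}

\bigskip
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Families with constant Milnor number}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\cV\subset B\times D$ is a flat deformation of an
isolated singularity $(V,0)$ which contains the axis $T=\{0\}\times D$.
Its fibres are reduced and of pure dimension $n$. We shrink $B$ and
$D$ when necessary. Let $\Lambda\subset T^*(B\times D)$ be the closure
of the conormal bundle of the smooth part of $\cV$. Thom's condition
for the family says that the hyperplane $\{t=0\}$ is not a limit of
tangent hyperplanes of $\cV$ at the origin, i.e., that
$(0,dt)\notin\Lambda$.

\begin{theorem}\label{t:thom}
If $\mu(V_t,0)$ does not depend on $t$, then each $V_t$ is smooth
outside $0$ and has the rational homology of a point, and Thom's
condition holds.
\end{theorem}

\begin{proof}
The first two statements follow from (\ref{e:semi}) and Proposition
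\ref{p:smooth}. They show that the sheaf $\bQ_{\cV}$ has no vanishing
cycles with respect to $t$. The vanishing cycle functor, suitably
shifted, is exact for the perverse t-structure. So it kills every
constituent of the perverse cohomology sheaves of $\bQ_{\cV}$, and in
particular the intersection complex of $\cV$.

By \cite{W} we may assume that $\cV\setminus T$, $T\setminus\{0\}$ and
$\{0\}$ form a Whitney stratification. The characteristic cycle of the
intersection complex is then $\Lambda$ plus a non-negative combination
of the conormal bundles of $T$ and of $\{0\}$. The graph of $dt$ meets
these three varieties only over the origin. By the index formula
\cite{Gi, Le}, the dimension of the space of vanishing cycles is the
local intersection number of this graph with the characteristic cycle.
This number would be positive if $(0,dt)$ were in $\Lambda$.
\end{proof}

For linear coordinates $x_1,\dots,x_N$ on $\bC^N$, put
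$L_j=\{x_1=\dots=x_j=0\}$. Call the coordinates {\em admissible} for
$(V,0)$ if $L_1,\dots,L_{n-1}$ are transversal to $V\setminus\{0\}$
near the origin. Generic coordinates are admissible. If $R$ is a
resolvent of $V$ and $j<n$, then $R|_{L_j}=R\otimes\cO_{L_j}$ is a
model of dimension $n-j$ with an isolated singularity. It defines
$V\cap L_j$, and it is a resolvent if $V$ is Cohen--Macaulay. Two
resolvents on $\bC^N$ are connected by an $\cO_{\bC^N}$-linear
quasi-isomorphism, which remains one on $L_j$. So
$\mu(R|_{L_j},0)$ does not depend on $R$.

\begin{definition}
The {\em total sectional Milnor number} of $(V,0)\subset(\bC^N,0)$ is
$$\mu^*(V,0)=\mult(V,0)-1+\min\sum_{j=0}^{n-1}\mu(R|_{L_j},0)\,,$$
where the minimum is taken over all admissible coordinates.
\end{definition}

For a hypersurface this is the sum of Teissier's numbers
$\mu^{(1)},\dots,\mu^{(n+1)}$.

\begin{theorem}\label{t:whitney}
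If $\mu^*(V_t,0)$ does not depend on $t$, then $\cV\setminus T$ is
smooth and the pair $(\cV\setminus T,T)$ satisfies the Whitney
conditions. In particular, the family $(V_t,0)\subset(\bC^N,0)$ is
topologically trivial.
\end{theorem}

We first show that no critical points of the coordinate functions
split off.

\begin{lemma}\label{l:polar}
Suppose that $\mu^*(V_t,0)$ is constant. Take admissible coordinates
which attain the minimum for $(V,0)$ and in which $L_n$ meets the
tangent cone of $V$ only at $0$. Then, near the origin of $\cV$:

{\rm(i)} $V_t\cap L_n=\{0\}$;

{\rm(ii)} $V_t\setminus\{0\}$ is smooth, and for $0\le j<n$ the
covectors $dx_1,\dots,dx_{j+1}$ are independent on $T_xV_t$ at each
point $x\ne0$ of $V_t\cap L_j$.
\end{lemma}

\begin{proof}
The map $(x_1,\dots,x_n)$ is finite on $V_t$ over a neighbourhood of
$0\in\bC^n$, and its degree is $\mult(V,0)$. Its local degree at $0$
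is at least $\mult(V_t,0)$. So $\mult(V,0)\ge\mult(V_t,0)$, and
equality implies (i).

Let $\cR$ be a resolvent of $\cV$. For $j<n$ its restriction to
$L_j\times D$ is a family of models. Indeed, the points of
$V_t\cap L_j$ at which $V_t$ is singular or not transversal to $L_j$
form an analytic set which meets $\{t=0\}$ at most at the origin. In
particular the coordinates are admissible for $(V_t,0)$. Theorem
\ref{t:semi} gives $\mu(R_0|_{L_j},0)\ge\mu(R_t|_{L_j},0)$.

Since $\mu^*$ is constant, all these inequalities are equalities. This
proves (i). By (\ref{e:semi}) it also shows that $V_t\cap L_j$ has
Euler characteristic $1$ and that $\mu(R_t|_{L_j},x)=0$ for $x\ne0$.
By Proposition \ref{p:smooth}, the embedding dimension of
$V_t\cap L_j$ at such a point is at most $n-j$. Therefore
$V_t\setminus\{0\}$ is smooth and transversal to $L_j$ for all $j<n$.

It remains to show that $\ell=x_{j+1}$ has no critical points on
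$W_t\setminus\{0\}$, where $W_t=V_t\cap L_j\cap\overline B$. By what we
have just proved there are none on $\ell^{-1}(0)$, and
$\chi(W_t\cap\ell^{-1}(0))=1$. Take $\eta$ small compared with the
radius of $B$ and $|t|$ small compared with $\eta$. Put
$A_t=W_t\cap\{|\ell|\le\eta\}$. The sets $W_t\cap\{|\ell|\ge\eta\}$
form a trivial family, and both $A_0$ and $W_0$ are contractible.
Hence $\chi(A_t)=\chi(W_t)=1$.

The function $\ell$ has no critical points on $W_0\setminus\{0\}$. So
it has finitely many on $W_t\setminus\{0\}$, and they lie in $A_t$.
Its fibres in $A_t$ are transversal to $\partial B$. By additivity of
the Euler characteristic over the disc $\{|\ell|\le\eta\}$,
$$\chi(A_t)=\chi(W_t\cap\ell^{-1}(0))+(-1)^{n-j}\sum_p\mu(\ell,p)\,.$$
Here $p$ runs over the critical points with $\ell(p)\ne0$, and
$\mu(\ell,p)>0$ is the usual Milnor number. So there are no such
points.
\end{proof}

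\begin{proof}[Proof of Theorem \ref{t:whitney}]
We may assume that $N>n$. We first note that the minimum in the
definition of $\mu^*(V,0)$ is attained outside any given countable
union of proper algebraic subsets of ${\rm GL}_N(\bC)$. To see this,
join minimizing coordinates to coordinates outside this union by a
complex line with parameter $s$. The models $R|_{L_j(s)}$ form
families near $s=0$. By Theorem \ref{t:semi} the coordinates are
minimizing for all small $s$, and only countably many values of $s$
are excluded.

In particular Lemma \ref{l:polar} applies, and $\cV\setminus T$ is
smooth. The equality for $j=0$ in its proof says that $\mu(V_t,0)$ is
constant, so Thom's condition holds by Theorem \ref{t:thom}.

Let $E\subset\cV\times\bP^{N-1}\times\check\bP^N$ be the closure of the
set of triples $((x,t),[x],H)$, where $(x,t)\in\cV\setminus T$ and $H$
is a hyperplane tangent to $\cV$ at $(x,t)$. It has pure dimension
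$N$. The preimage $\cD$ of $T$ in $E$ is locally defined by one
equation and has pure dimension $N-1$. We may assume that the Whitney
conditions hold along $T\setminus\{0\}$ \cite{W}. So on every component
of $\cD$ which does not lie over the origin, all points
$((0,t),\lambda,H)$ satisfy $H\supset\lambda\oplus T$. If this
inclusion holds on the whole of $\cD$, then the Whitney conditions
hold at the origin too. Thus it is enough to show that no component of
$\cD$ lies over the origin.

By Thom's condition, intersecting $H$ with $\bC^N=\{t=0\}$ defines a
holomorphic map
$$\gamma:E\to\bP^{N-1}\times\check\bP^{N-1}\,.$$
It is finite on the fibre $\cD_t$ of $\cD$ over each point of $T$,
because $\cD_t$ is compact and the fibres of a projection from a point
are affine lines. For $0\le j\le N-1$ put
$$Z_j=\bP(L_j)\times\bP\langle dx_1,\dots,dx_{j+1}\rangle\,.$$
These subvarieties have codimension $N-1$, and their classes form a
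basis of the middle homology of $\bP^{N-1}\times\check\bP^{N-1}$. The
group ${\rm GL}_N(\bC)$ has two orbits on this product, the incidence
hypersurface and its complement. Each $Z_j$ meets each orbit in
codimension $N-1$.

Fix a sequence $t_i\to0$, $t_i\ne0$, with $\dim\cD_{t_i}\le N-2$.
Apply Kleiman's theorem \cite{Kl} in both orbits to the projective
varieties $\gamma(\cD_0)$ and $\gamma(\cD_{t_i})$. By the first
paragraph we can choose coordinates as in Lemma \ref{l:polar} such
that each $\gamma^{-1}(Z_j)$ meets $\cD_0$ in a finite set and misses
all $\cD_{t_i}$. Then $\gamma^{-1}(Z_j)\cap\cD$ contains no germ of a
curve through a point of $\cD_0$.

Suppose that a component of $\cD$ lies over the origin. Its image
under $\gamma$ has dimension $N-1$, so it meets some $Z_j$. The set
$\gamma^{-1}(Z_j)$ is locally given by $N-1$ equations in $E$. Hence it
contains a curve through a point of $\cD_0$, and this curve does not
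lie in $\cD$. We obtain points $(x,t)\in\cV\setminus T$, arbitrarily
close to the origin, such that $x\in L_j$ and $dx_1,\dots,dx_{j+1}$
are dependent on $T_xV_t$. This contradicts Lemma \ref{l:polar}\,(i)
if $j\ge n$, and Lemma \ref{l:polar}\,(ii) if $j<n$.

Topological triviality now follows from Thom's first isotopy lemma.
\end{proof}

\begin{remark}
For hypersurfaces and complete intersections the converse of Theorem
\ref{t:whitney} holds \cite{BS, Ga}. We do not claim a converse in
general.
\end{remark}

\bigskip
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finiteness of the number of topological types}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For the last property the top summand $\mu_n$ is enough. For curves,
the theorem is therefore a statement about the invariant $\nu$ of
\cite{EGS}.

\begin{theorem}\label{t:finite}
Fix $n$ and $m$. The minimally embedded isolated singularities
$(V,0)\subset(\bC^N,0)$ of dimension $n$ with $\mu_n(V,0)\le m$ have
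only finitely many embedded topological types.
\end{theorem}

By Proposition \ref{p:smooth} we may fix $N$. We may assume that
$m\ge1$, and we put $a=m+1$. Let $f=(f_1,\dots,f_s)$ generate the
ideal of $V$; we need no bound on $s$. Below, constants and
neighbourhoods may depend on $V$ and $f$, but exponents depend only
on $m$.

\begin{lemma}\label{l:loj}
There is $c>0$ such that $|df_x(w)|\ge c\,|x|^a|w|$ for all
$x\in V\setminus\{0\}$ near the origin and all $w$ orthogonal to
$T_xV$.
\end{lemma}

\begin{proof}
By (\ref{e:top}) the subspace $d\Omega^n_{V,0}$ of
$\Omega^{n+1}_{V,0}$ has dimension at most $m$. Let $\ell$ be a linear
function and $dx_A$ a product of $n$ of the $dx_i$. The $m+1$ forms
$\ell^kd\ell\wedge dx_A$, $0\le k\le m$, are exact, so they are
linearly dependent. A non-zero polynomial in $\ell$ is a power of
$\ell$ times a unit. Hence $\ell^md\ell\wedge dx_A=0$.

Put $\ell=x_i+ux_j$ and take the coefficient of $u$. This gives
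$$(x_i^m\,dx_j+m\,x_i^{m-1}x_j\,dx_i)\wedge dx_A=0\,.$$
Multiplication by $x_i$ kills the second term. So $x_i^a$ annihilates
$\Omega^{n+1}_{V,0}$. Thus, for each product $dx_{A'}$ of $n+1$
differentials, there are holomorphic forms $\eta_k$ and $\eta'_k$ on
$(\bC^N,0)$ with
$$x_i^a\,dx_{A'}=\sum_k df_k\wedge\eta_k+\sum_k f_k\eta'_k\,.$$
Evaluate this at $x\in V\setminus\{0\}$ on $w,v_1,\dots,v_n$, where
$w$ is a unit normal vector and $v_1,\dots,v_n$ is an orthonormal
basis of $T_xV$. The right hand side is $O(|df_x(w)|)$. Since
$\sum_{A'}|dx_{A'}(w,v_1,\dots,v_n)|^2=1$, the lemma follows.
\end{proof}

Truncating the equations would in general lower the dimension of $V$.
Instead we truncate the function $|f|^2$ and recover $V$ as a valley
of the resulting polynomial.

\begin{proof}[Proof of Theorem \ref{t:finite}]
Put $e=4a+1$ and $k=6a+2$. Let $P$ be a real polynomial of degree at
most $k$ on $\bC^N=\bR^{2N}$. For $y\ne0$ let $\Pi(y)$ be the
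orthogonal projection onto the sum of the eigenspaces of the Hessian
of $P$ at $y$ with eigenvalues greater than $|y|^{2a+1}$. Put
$$M(P)=\{y\ne0:\ \Pi(y)\nabla P(y)=0\}\,.$$
These sets form a semialgebraic family over the finite dimensional
space of all $P$. By Hardt's triviality theorem \cite{Ha}, the triples
$(\bC^N,M(P),0)$ have finitely many homeomorphism types. Each $M(P)$
has finitely many connected components near $0$. It is therefore
enough to prove the following claim.

\smallskip
{\em If $P$ is the Taylor polynomial of degree $k$ of $|f|^2$, then a
homeomorphism of $(\bC^N,0)$ carries $V\setminus\{0\}$ onto an open and
closed subset of the germ of $M(P)$.}
\smallskip

Let $x\in V\setminus\{0\}$ and $\rho=|x|$. Let $N_x$ be the normal
space of $V$ at $x$, and $\Pi_x$ the orthogonal projection onto it.
Compose $f$ with the orthogonal projection onto the image of $df_x$.
By Lemma \ref{l:loj} and the implicit function theorem, the zero set
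of this map in a neighbourhood of $x$ of size $c'\rho^a$ is a graph
over a ball in $T_xV$, with second derivatives $O(\rho^{-a})$. This
graph is connected, has dimension $n$ and contains the part of $V$ in
that neighbourhood, so it equals that part. Since $e>a$, it follows
that near the origin
$$\cN=\{x+w:\ x\in V\setminus\{0\},\ w\in N_x,\ |w|\le|x|^e\}$$
is a closed tubular neighbourhood of $V\setminus\{0\}$ in
$\bC^N\setminus\{0\}$.

The gradient of $|f|^2$ vanishes at $x$, and its Hessian $H_x$ is the
form $v\mapsto2|df_x(v)|^2$. The kernel of $H_x$ is $T_xV$, and its
other eigenvalues are at least $2c^2\rho^{2a}$. For $y=x+w\in\cN$ one
has
$$\nabla P(x)=O(\rho^k)\,,\qquad\nabla P(y)=O(\rho^e)\,,\qquad
{\rm Hess}\,P(y)=H_x+O(\rho^e)\,.$$
So ${\rm Hess}\,P(y)$ has $2n$ eigenvalues of size $O(\rho^e)$, and
the others are at least $c^2\rho^{2a}$. The threshold $|y|^{2a+1}$
lies in the gap between the two groups. Hence $\Pi$ is smooth on
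$\cN$, and the usual estimates for spectral projections give
$$\Pi(y)=\Pi_x+O(\rho^{e-2a})\,,\qquad D\Pi(y)=O(\rho^{-2a})\,.$$
In particular $\Pi_x$ is injective on the image of $\Pi(y)$. So
$y\in M(P)$ if and only if $w$ is a zero of the map
$$G_x(w)=\Pi_x\,\Pi(x+w)\,\nabla P(x+w)\in N_x\,.$$
By the estimates above,
$$G_x(0)=O(\rho^k)\,,\qquad DG_x=H_x|_{N_x}+O(\rho^{e-2a})\,.$$
Consider the map $w\mapsto w-(H_x|_{N_x})^{-1}G_x(w)$ on the ball
$|w|\le\rho^e$ in $N_x$. Its Lipschitz constant is
$O(\rho^{e-4a})=O(\rho)$, and it moves $0$ by
$O(\rho^{k-2a})=O(\rho^{e+1})$. For small $\rho$ it is a contraction
of this ball. Therefore $G_x$ has a unique zero $w(x)$ in the ball.
This zero depends continuously on $x$, and $w(x)=O(\rho^{e+1})$.

Thus $M(P)\cap\cN=\{x+w(x)\}$ lies in the interior of $\cN$, so it is
open and closed in $M(P)$ near the origin. The map
$$x+w\ \mapsto\ x+w+\left(1-\frac{|w|}{|x|^e}\right)w(x)$$
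is a homeomorphism of each normal ball and is the identity on its
boundary. Extended by the identity outside $\cN$, it is a
homeomorphism of $(\bC^N,0)$ which carries $V\setminus\{0\}$ onto
$M(P)\cap\cN$. This proves the claim.
\end{proof}

\begin{remark}
By Proposition \ref{p:smooth}, the Milnor number drops in every
smoothing of a singular point, even when the Milnor fibre is a
rational homology ball. A different question, which goes back to
\cite{FK}, is whether the Milnor fibre of a singular point can be an
integral homology ball. Our results do not decide it.
\end{remark}

\bigskip
\end{document}
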